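# Local analytic rigidity of Hénon maps: foliations and conjugacies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the forward Julia set of a complex Hénon map is never, near any of its points, a union of leaves of a holomorphic foliation. This answers Question 31 of the list of open problems on Hénon maps. We also prove, in every dimension, that a biholomorphism conjugating two Hénon–Sibony maps on arbitrarily small pieces of their Julia sets is the restriction of a polynomial automorphism. Both results follow from a local criterion for rationality.

## 1. Introduction

A polynomial automorphism $f$ of $\mathbb C^k$ is a *Hénon–Sibony map* if the indeterminacy sets of $f$ and $f^{-1}$ in $\mathbb P^k$ are nonempty and disjoint. Put $d_\pm=\deg f^{\pm1}\ge2$. Let $K^\pm$ be the sets of points with bounded forward and backward orbit, let $J^\pm=\partial K^\pm$, and let $J^*=J_f^*$ be the support of the equilibrium measure. Every polynomial automorphism of $\mathbb C^2$ of positive entropy is polynomially conjugate to a composition of Hénon maps [FM], which is a Hénon–Sibony map.

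Buzzard and Fornæss [BF] proved that holomorphic compositional roots of Hénon maps are polynomial. Their idea is that a solution of a functional equation involving $f$ inherits the scaling of the two Green functions $G^+$ and $G^-$, and that the two resulting growth bounds together force it to be algebraic. Their argument needs a solution defined on all of $\mathbb C^2$. We make the idea work for solutions defined only on a small ball, and apply it to two other problems.

### Foliations

One says that $J^+$ is *subordinate* to a foliation of an open set $U$ if $J^+\cap U$ is a nonempty union of leaves. Question 31 of [P], as formulated in [CD2, §1.2], asks whether $J^+$ can be locally subordinate to a holomorphic foliation.

Brunella [Br] proved that a Hénon map preserves no algebraic foliation. Cantat and Dujardin [CD2] proved that $J^+$ is not subordinate to a holomorphic, or even real-analytic, foliation by Riemann surfaces of all of $\mathbb C^2$. They also gave partial answers to the local question, for instance near $J^*$ when the Julia set is disconnected, and for $J^-$ when $|\operatorname{Jac}f|<1$. We answer it in general.

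**Theorem A.** *Let $f$ be a polynomial automorphism of $\mathbb C^2$ of positive entropy. There is no open set in which $J^+$ is subordinate to a holomorphic foliation, even one with isolated singularities. The same holds for $J^-$.*

In particular, the stable lamination of a hyperbolic Hénon map does not extend to a holomorphic foliation near any point.

### Conjugacies

Confirming a conjecture of Friedland and Milnor, Cantat and Dujardin [CD1] proved that a biholomorphism of $\mathbb C^2$ conjugating two polynomial automorphisms of positive entropy is polynomial. In [CD2] they treat real-analytic diffeomorphisms of $\mathbb C^2$ under a generic hypothesis. Related results on global automorphisms of $\mathbb C^2$ are in [BPV, BV]. In higher dimension, Vigny [V] proved that Hénon–Sibony maps with the same $K^+$ share an iterate.

To my knowledge, the following theorem is new even for $k=2$.

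**Theorem B.** *Let $f,g$ be Hénon–Sibony maps of $\mathbb C^k$. Let $\varphi:U\to V$ be a biholomorphism between connected open sets with $\varphi(U\cap J_f^*)=V\cap J_g^*\neq\emptyset$. Suppose that, for all $x,y\in U\cap J_f^*$ and $n\in\mathbb Z$,*
$$f^n(x)=y\iff g^n(\varphi(x))=\varphi(y).$$
*Then $\varphi$ is the restriction of a polynomial automorphism $\Phi$ satisfying $\Phi\circ f=g\circ\Phi$.*

**Corollary C.** *Let $f,g$ be Hénon–Sibony maps of $\mathbb C^k$.*

1. *A conjugacy from $f|_{J_f^*}$ to $g|_{J_g^*}$ that extends biholomorphically to a neighbourhood of $J^*_f$ extends to a polynomial automorphism conjugating $f$ to $g$.*
2. *Every biholomorphism of $\mathbb C^k$ conjugating $f$ to $g$ is a polynomial automorphism.*

Part 2 extends the theorem of [CD1] to all dimensions. For one-variable analogues of Theorem B, where the conclusion is an algebraic correspondence, see [I].

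### The rationality criterion

Put $dd^c=\frac i\pi\partial\bar\partial$ and $\beta=dd^c|z|^2$. Fix a Hénon–Sibony map $f$ and a ball $U$ meeting $J^*$. For a meromorphic function $u$ on $U$, with polar divisor $\operatorname{Pol}u$, set
$$M(u)=\int_U\log^+|u|\,\beta^k+\int_U[\operatorname{Pol}u]\wedge\beta^{k-1}\in[0,\infty].$$

Call a sequence $h=(h_n)_{n\in\mathbb Z}$ of meromorphic functions on $U$ *compatible* if, for all $m,n\in\mathbb Z$,
$$h_{m+n}=h_m\circ f^n\quad\text{near every point of }J^*\cap U\cap f^{-n}(U).$$
Define
$$\delta_\pm(h)=\limsup_{n\to+\infty}d_\pm^{-n}M(h_{\pm n}),\qquad \delta(h)=\delta_+(h)+\delta_-(h).$$

**Theorem D.** *If $h$ is compatible and $\delta(h)<\infty$, then $h_0$ is the restriction of a rational function, and $h_n=h_0\circ f^n$ for all $n$.*

In [BF], the forward and backward bounds control growth at infinity. Here they control the intersection of a zero divisor with two Green currents inside $U$. This bounds orders of vanishing, and Siegel's classical counting argument [Sg] then gives algebraicity.

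## 2. Background

We use the following facts about Hénon–Sibony maps; see [Si] and [DS, §8].

- The functions $G^\pm=\lim d_\pm^{-n}\log^+|f^{\pm n}|$ are continuous, nonnegative and plurisubharmonic (psh). They satisfy $G^\pm\circ f^{\pm1}=d_\pm G^\pm$ and $K^\pm=\{G^\pm=0\}$. The set $K^+\cap K^-$ is compact.
- Put $T_\pm=dd^cG^\pm$. There is an integer $1\le s\le k-1$ such that $d_+^s=d_-^{k-s}$, the current $T_+^s$ is supported on $K^+$, and $T_-^{k-s}$ is supported on $K^-$.
- The equilibrium measure $\mu=T_+^s\wedge T_-^{k-s}$ is an invariant, mixing probability measure. It gives no mass to local analytic hypersurfaces.

On bounded sets, $\log^+|f^{\pm n}|=O(d_\pm^n)$. Products of currents are taken in the sense of Bedford and Taylor; see [D, Ch. III].

Set
$$G=G^++G^-,\qquad T=dd^cG,\qquad R^-=T_+^{s-1}\wedge T_-^{k-s},\qquad R^+=T_+^s\wedge T_-^{k-s-1}.$$
We have $T_+^{s+1}=dd^c(G^+T_+^s)=0$, and likewise $T_-^{k-s+1}=0$. Hence
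$$T\wedge R^\pm=\mu,\qquad T^k=\tbinom ks\mu,\qquad T^{k-1}=\tbinom{k-1}{s-1}R^-+\tbinom{k-1}{s}R^+.\tag{1}$$
Also $f^*R^-=d_+^{s-1}d_-^{-(k-s)}R^-=d_+^{-1}R^-$. So for every smooth $(1,1)$-form $\alpha$ on an open set,
$$(f^{-n})^*\alpha\wedge R^-=d_+^{-n}\,(f^n)_*(\alpha\wedge R^-).\tag{2}$$
Replacing $f$ by $f^{-1}$ exchanges the signs $\pm$ and leaves $G$ and $\mu$ unchanged.

## 3. A zero estimate

In this section, constants denoted $C$ depend only on $f$, $U$ and fixed auxiliary choices. We write $\|\nu\|_W$ for the total variation of a measure $\nu$ on $W$.

**Lemma 1.** *There is an open set $W\Subset U$ with $\mu(W)>0$ and the following properties.*

*(a) If $Z\subset U$ is an analytic hypersurface or is empty, and $S$ is a smooth closed semipositive $(1,1)$-form on $U\setminus Z$, then*
$$\int_{W\setminus Z}S\wedge\beta^{k-1}\le C\int_{W\setminus Z}S\wedge(R^-+R^+).$$

*(b) If $\xi\ge0$ is a smooth function on $U$, then*
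$$\int_W\xi\,\beta\wedge R^\pm\le C\int_W\xi\,d\mu+C\,\|dd^c\xi\wedge R^\pm\|_W.$$

*Proof.* Take a ball $B\Subset U$ meeting $J^*$. By the Bedford–Taylor solution of the Dirichlet problem [BT], there is a function $u\ge G$, continuous on $\overline B$ and psh on $B$, with $u=G$ on $\partial B$ and $(dd^cu)^k=0$. Since $T^k\ne0$ on $B$, there is $x_0\in B$ with $u(x_0)-G(x_0)=3c>0$.

Choose a slightly smaller concentric ball $B'\ni x_0$ with $u-G<c$ on $\partial B'$. Choose a smooth strictly psh function $\psi$ near $\overline{B'}$ with $|\psi-(u-2c)|<c$ on $\overline{B'}$. Then $\psi<G$ on $\partial B'$ and $\psi(x_0)>G(x_0)$. Thus
$$W=\{z\in B':\psi(z)>G(z)\}$$
is nonempty, $\psi=G$ on $\partial W$, and $\beta\le C\,dd^c\psi$ on $W$.

Write $Z=\{a=0\}$, with $a$ holomorphic on $U$ and $|a|\le1$ on $W$. Take $a=1$ if $Z$ is empty. For $\eta>0$, define on $W$
$$\theta_\eta=\max(\psi-\eta+\eta\log|a|-G,\ 0).$$
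This function is continuous, has compact support in $W\setminus Z$, and is bounded independently of $\eta$. The function $G+\theta_\eta$ is psh. On the open set $W_\eta=\{\theta_\eta>0\}$ we have $dd^c(G+\theta_\eta)=dd^c\psi$. The sets $W_\eta$ increase to $W\setminus Z$ as $\eta\downarrow0$.

By positivity and Stokes' theorem,
$$\int_{W_\eta}S\wedge(dd^c\psi)^{k-1}\le\int_{W\setminus Z}S\wedge\big(dd^c(G+\theta_\eta)\big)^{k-1}=\int_{W\setminus Z}S\wedge T^{k-1}.$$
Letting $\eta\downarrow0$ and using (1) gives (a).

Now take $a=1$. The same argument gives $0<\int_W(dd^c\psi)^k\le\int_WT^k$, so $\mu(W)>0$. Finally,
$$\int_{W_\eta}\xi\,dd^c\psi\wedge R^\pm\le\int_W\xi\,dd^c(G+\theta_\eta)\wedge R^\pm=\int_W\xi\,d\mu+\int_W\theta_\eta\,dd^c\xi\wedge R^\pm.$$
This gives (b). ∎

Fix $\chi\in C_c^\infty(U)$ with $\chi\ge0$ and $\int\chi\,d\mu=1$. For $n\ge1$, let $O_n$ be the union of the components of $U\cap f^n(U)$ that meet $J^*$. Define
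$$\rho_n=\chi\circ f^{-n}\ \text{ on }O_n,\qquad\rho_n=0\ \text{ on }U\setminus O_n.$$
Since $\chi\circ f^{-n}$ has compact support in $f^n(U)$, near each point of $U$ the function $\rho_n$ coincides either with $\chi\circ f^{-n}$ or with $0$. In particular, it is smooth. On $J^*\cap U$ it equals $\chi\circ f^{-n}$.

The next lemma shows that the sets $O_n$, where compatibility can be used, capture all of $R^-$ in $W$. It uses the observation, familiar from [BS1, BS2], that derivatives of cutoff functions become negligible under iteration.

**Lemma 2.** *The averages $A_N=\frac1N\sum_{n=N+1}^{2N}\rho_n$ converge to $1$ in $L^2(W,\beta\wedge R^-)$.*

*Proof.* Apply Lemma 1(b) to $\xi_N=(A_N-1)^2$. By the mean ergodic theorem, $\int_W\xi_N\,d\mu\to0$.

By (2) and the local description of $\rho_n$,
$$\|dd^c\rho_n\wedge R^-\|_U+\|d\rho_n\wedge d^c\rho_n\wedge R^-\|_U\le Cd_+^{-n}.$$
The functions $A_N$ are uniformly bounded, and
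$$dd^c\xi_N=2(A_N-1)\,dd^cA_N+2\,dA_N\wedge d^cA_N.$$
By the Cauchy–Schwarz inequality,
$$0\le dA_N\wedge d^cA_N\le\frac1N\sum_{n=N+1}^{2N}d\rho_n\wedge d^c\rho_n.$$
Hence $\|dd^c\xi_N\wedge R^-\|_W=O(d_+^{-N})$, and the lemma follows. ∎

**Lemma 3.** *Let $h$ be compatible, let $Z$ be the support of $\operatorname{Pol}h_0$, and let $0<\varepsilon\le1$. On $U\setminus Z$ put $S=\frac12dd^c\log(\varepsilon^2+|h_0|^2)$. Then*
$$\int_{W\setminus Z}S\wedge R^-\le C\delta_+(h),\qquad\int_{W\setminus Z}S\wedge R^+\le C\delta_-(h),$$
*where $C$ is independent of $h$ and $\varepsilon$.*

*Proof.* By symmetry it suffices to prove the first inequality. Consider the currents on $U$
$$S_n=\tfrac12dd^c\log(\varepsilon^2+|h_n|^2)+[\operatorname{Pol}h_n].$$
If locally $h_n=a/b$ in lowest terms, then $S_n=\frac12dd^c\log(|a|^2+\varepsilon^2|b|^2)$. So $S_n$ is positive and closed, and it is smooth away from the poles of $h_n$.

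Fix $\chi'\in C_c^\infty(U)$ with $0\le\chi'\le1$ and $\chi'=1$ near $\operatorname{supp}\chi$. The current $R^-$ is a product of $(1,1)$-currents with continuous potentials. The Chern–Levine–Nirenberg inequality [D, III.3], followed by integration by parts, therefore gives
$$\int\chi\,S_n\wedge R^-\le C\int\chi'\,S_n\wedge\beta^{k-1}\le C\big(M(h_n)+1+|\log\varepsilon|\big).\tag{3}$$

Compatibility and the identity theorem give $h_0=h_n\circ f^{-n}$ on $O_n$. Thus $S=(f^{-n})^*S_n$ on $O_n\setminus Z$, and (2) gives
$$\int_{W\setminus Z}\rho_n\,S\wedge R^-\le d_+^{-n}\int\chi\,S_n\wedge R^-.\tag{4}$$

On $W\setminus Z$ the form $S$ is smooth, so the measure $S\wedge R^-$ is absolutely continuous with respect to $\beta\wedge R^-$. By Lemma 2, a subsequence of $(A_N)$ tends to $1$ almost everywhere for this measure. Fatou's lemma, (4) and (3) now yield
$$\int_{W\setminus Z}S\wedge R^-\le\limsup_{n\to\infty}\int_{W\setminus Z}\rho_n\,S\wedge R^-\le C\delta_+(h).\qquad∎$$

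Fix a ball $B_0\Subset W$.

**Proposition 4.** *There is a constant $C_1$ such that, if $h$ is compatible, $h_0\not\equiv0$, and $h_0$ is holomorphic at $x\in B_0$, then*
$$\operatorname{ord}_xh_0\le C_1\delta(h).$$

*Proof.* Lemmas 1(a) and 3 give $\int_{W\setminus Z}S\wedge\beta^{k-1}\le C\delta(h)$ for every $\varepsilon$. As $\varepsilon\to0$, the forms $S$ converge weakly on $U\setminus Z$ to the current $[\operatorname{Zer}h_0]$ of the zero divisor. This divisor has no component in common with $Z$, so its current gives no mass to $Z$. Therefore
$$\int_W[\operatorname{Zer}h_0]\wedge\beta^{k-1}\le C\delta(h).$$
By Lelong's inequality, the left side is at least $c_kr^{2k-2}\operatorname{ord}_xh_0$, where $r=\operatorname{dist}(B_0,\partial W)$ and $c_k>0$ depends only on $k$. ∎

**Corollary 5.** *No algebraic hypersurface of $\mathbb C^k$ is $f$-invariant.*

For $k=2$ this is due to Bedford and Smillie [BS1].

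*Proof.* A reduced equation $P$ of such a hypersurface would satisfy $P\circ f=\lambda P$ for some $\lambda\in\mathbb C^*$. Take $x\in B_0$. The sequence $h_n=P\circ f^n-P(x)=\lambda^nP-P(x)$ is compatible and has $\delta(h)=0$. But $h_0\not\equiv0$ vanishes at $x$, contradicting Proposition 4. ∎

## 4. Proof of Theorem D

Let $\mathcal A$ be the set of compatible sequences with $\delta(h)<\infty$. We have
$$M(uv)\le M(u)+M(v),\qquad M(u+v)\le M(u)+M(v)+C,$$
so $\mathcal A$ is a ring under termwise operations. It contains $\mathbb C[z]=\mathbb C[z_1,\dots,z_k]$, through $P\mapsto(P\circ f^n)_n$. The shift $(\sigma h)_n=h_{n+1}$ is an automorphism of $\mathcal A$, and it acts on $\mathbb C[z]$ by $P\mapsto P\circ f$.

**Step 1: the map $h\mapsto h_0$ is injective on $\mathcal A$.** By mixing, there is $n_0$ such that $J^*\cap U\cap f^{-n}(U)\ne\emptyset$ whenever $|n|\ge n_0$. Since $U$ is connected, $h_m=0$ implies $h_{m+n}=0$ for all such $n$. Every integer is a sum of two such integers, so $h_0=0$ implies $h=0$.

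We may therefore regard $\mathcal A$ as a subring of the field of meromorphic functions on $U$. Let $L$ be its field of fractions.

**Step 2: $L$ is a finite extension of $\mathbb C(z)$.** Let $e^1,\dots,e^r\in\mathcal A$ be linearly independent over $\mathbb C(z)$. Choose $x\in B_0$ at which all the $e_0^i$ are holomorphic. The elements $h=\sum P_ie^i$ with $\deg P_i\le N$ form a complex vector space of dimension $r\binom{N+k}k$. For each of them,
$$\log^+|h_n|\le N\log^+|f^n|+\sum_i\log^+|e^i_n|+O(1),\qquad\operatorname{Pol}h_n\le\sum_i\operatorname{Pol}e_n^i,$$
where the $O(1)$ does not depend on $n$. Hence
$$\delta(h)\le C_0N+\sum_i\delta(e^i),$$
with $C_0$ depending only on $f$ and $U$.

By Proposition 4, taking the jet of $h_0$ at $x$ of order $\ell_N=\lfloor C_1(C_0N+\sum\delta(e^i))\rfloor$ is injective on this space. Thus
$$r\binom{N+k}k\le\binom{\ell_N+k}k.$$
Letting $N\to\infty$ gives $r\le(C_0C_1)^k$. The $\mathbb C(z)$-span of $\mathcal A$ is therefore an integral domain of finite dimension over $\mathbb C(z)$. So it is a field, and it equals $L$.

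**Step 3: $L=\mathbb C(z)$.** Let $\pi:Y\to\mathbb C^k$ be the normalization of $\mathbb C^k$ in $L$. The variety $Y$ is irreducible, and $\pi$ is finite of degree $[L:\mathbb C(z)]$. The shift extends to $L$ and preserves the integral closure of $\mathbb C[z]$. It thus defines an automorphism $F$ of $Y$ with $\pi\circ F=f\circ\pi$.

It follows that the proper algebraic subset $\Sigma\subset\mathbb C^k$ over which $\pi$ fails to be étale is $f$-invariant. So is the union of its components of codimension one. By Corollary 5 this union is empty, and hence $\mathbb C^k\setminus\Sigma$ is simply connected. Its covering space $\pi^{-1}(\mathbb C^k\setminus\Sigma)$ is connected, because $Y$ is irreducible. So $\deg\pi=1$.

Thus each $h\in\mathcal A$ satisfies $Qh=P$ in $\mathcal A$, for some polynomials $P$ and $Q\ne0$. This says that $h_n=(P/Q)\circ f^n$ for all $n$. ∎

## 5. Conjugacies

**Proposition 6.** *Let $f$ be a Hénon–Sibony map of $\mathbb C^k$, and let $U$ be a connected open set meeting $J^*_f$. Let $g$ be any polynomial automorphism of $\mathbb C^m$, and put $D_\pm=\deg g^{\pm1}$. Let $\varphi:U\to\mathbb C^m$ be holomorphic, with*
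$$\varphi(f^n(z))=g^n(\varphi(z))\quad\text{whenever }n\in\mathbb Z\text{ and }z\in J_f^*\cap U\cap f^{-n}(U).\tag{5}$$

*(a) If $\varphi$ is an immersion, then $D_+\ge d_+$ and $D_-\ge d_-$.*

*(b) If $D_+\le d_+$ and $D_-\le d_-$, then $\varphi$ is the restriction of a polynomial map $\Phi$ with $\Phi\circ f=g\circ\Phi$.*

*Proof.* We may shrink $U$ to a ball meeting $J^*_f$ on which $\varphi$ is bounded. Since $\mu$ charges no hypersurface, (5) holds as an identity of germs at each point $z$ in question. Let $h^j_n$ be the $j$-th coordinate of $g^n\circ\varphi$. Then each sequence $h^j$ is compatible, and
$$M(h^j_{\pm n})=O(D_\pm^n+n)\qquad(n\to+\infty).$$

(a) Suppose $D_+<d_+$. Then $\delta_+(h^j)=0$ for all $j$. Put $\omega=\sum_jdd^c\log(1+|\varphi_j|^2)$. Lemma 3 gives $\omega\wedge R^-=0$ on $W$. Since $\varphi$ is an immersion, $\omega$ is strictly positive, so $R^-=0$ on $W$. By (1), this contradicts $\mu(W)>0$. The inequality $D_-\ge d_-$ is symmetric.

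(b) Here $\delta(h^j)<\infty$ for all $j$. By Theorem D, $\varphi$ extends to a rational map $\Phi$ with $g\circ\Phi=\Phi\circ f$. Since $f$ and $g$ are automorphisms, $\Phi$ is regular at $z$ if and only if it is regular at $f(z)$. The set where $\Phi$ is not regular is empty or a hypersurface, and it is $f$-invariant. By Corollary 5 it is empty. ∎

*Proof of Theorem B.* The map $\varphi$ satisfies (5). So does $\varphi^{-1}$, with $f$ and $g$ exchanged. By Proposition 6(a), $\deg f^{\pm1}=\deg g^{\pm1}$. By Proposition 6(b), both $\varphi$ and $\varphi^{-1}$ extend to polynomial semiconjugacies. These are inverse to each other by the identity theorem. ∎

*Proof of Corollary C.* For part 1, apply Theorem B on a small ball $U$ meeting $J_f^*$. The resulting $\Phi$ agrees with the given conjugacy on $J_f^*\cap\bigcup_nf^n(U)$, which is dense in $J_f^*$ by ergodicity.

For part 2, the conjugacy and its inverse both satisfy (5) with $U=\mathbb C^k$, so the proof of Theorem B applies. ∎

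## 6. Foliations

We now prove Theorem A. It suffices to treat $J^+$, and we may assume that $f$ is a composition of Hénon maps, of degree $d=d_+=d_-$. We may also replace $f$ by a positive iterate. We use three further known results.

- **(i)** The function $G^+$ is pluriharmonic off $K^+$, and $J^*\subset J^+=\operatorname{supp}T_+$. Saddle periodic points exist and belong to $J^*$. The stable manifold of each is dense in $J^+$ [BS1, BS2, BLS].
- **(ii)** Let $p$ be a saddle fixed point with unstable eigenvalue $\lambda$. There are holomorphic coordinates $(x,y)\in\mathbb D^2$ centred at $p$, with $W^s_{\rm loc}(p)=\{x=0\}$ and $W^u_{\rm loc}(p)=\{y=0\}$, and there is $r_0>0$, such that $f^n(\lambda^{-n}x,y)\to(x,0)$ uniformly for $|x|\le r_0$ and $|y|<1$. See [DF, Lemma 4.2] and [CD2, §2.2].
- **(iii)** The map $f$ preserves no singular algebraic foliation of $\mathbb C^2$ [Br].

Call a point *foliated* if some neighbourhood of it carries a nonsingular holomorphic foliation along whose leaves $G^+$ is constant. The set of foliated points is open and $f$-invariant.

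The next lemma is essentially [CD2, Lemma 4.6]. We include a short proof.

**Lemma 7.** *If $J^+$ is subordinate to a holomorphic foliation in some open set, then some point of $J^+$ is foliated.*

*Proof.* The current $T_+$ has a continuous potential, so no nonempty relatively open part of $J^+$ lies in an analytic curve. In particular, we can choose a nonsingular flow box $\mathbb D^2$, with leaves $\{t\}\times\mathbb D$, that meets $J^+$. Write $(t,y)$ for its coordinates.

Each leaf is contained in $\partial K^+$ or disjoint from it. So on each leaf, $G^+$ is either identically zero or positive and harmonic. In the second case, Harnack's inequality gives
$$|\partial_yG^+|\le \frac{2G^+}{1-|y|}.$$
Hence the function equal to $\partial_yG^+$ off $K^+$ and to $0$ on $K^+$ is continuous, and it is holomorphic where it is nonzero. By Radó's theorem it is holomorphic on the box. It vanishes on $J^+$, so it vanishes identically. Thus $G^+$ is constant on the leaves. ∎

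The point given by Lemma 7 need not lie in $J^*$. The next lemma moves it there.

**Lemma 8.** *Let $p$ be a saddle fixed point. If some point $q\in W^s(p)$ is foliated, then $p$ is foliated.*

*Proof.* Use the coordinates in (ii). Replacing $q$ by a forward image, we may assume $q=(0,y_q)$. We write $\mathbb D(a,r)$ for an open disc and $\mathbb D_r=\mathbb D(0,r)$.

**Step 1: graphs over the whole disc on which $G^+$ is constant.** The manifold $W^u(p)\subset K^-$ is a nonconstant entire curve, so it is not contained in the compact set $K^+\cap K^-$. Therefore $G^+(x,0)$, which vanishes at $0$, is not identically zero near $0$. So we can choose $a$ with
$$0<|a|<r_0,\qquad G^+(a,0)>0,\qquad\partial_xG^+(a,0)\neq0.$$
Near $(a,0)$, write $G^+=\operatorname{Re}H$ with $H$ holomorphic. Choose a small closed disc $\Delta\subset\{0<|x|<r_0\}$, centred at $a$, on which $H(\cdot,0)$ is injective. By (ii),
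$$H_n(x,y):=H\big(f^n(\lambda^{-n}x,y)\big)\longrightarrow H(x,0)$$
uniformly on $\Delta\times\mathbb D$. Also $\operatorname{Re}H_n(x,y)=d^nG^+(\lambda^{-n}x,y)$.

By Rouché's theorem there are $r'>0$ and $n_1$ with the following property. For $n\ge n_1$, $x_0\in\mathbb D(a,r')\subset\Delta$ and $y\in\mathbb D$, the equation $H_n(x,y)=H_n(x_0,y_q)$ has exactly one solution $x$ in the interior of $\Delta$, and this solution is simple. Put
$$E=\bigcup_{n\ge n_1}\lambda^{-n}\,\mathbb D(a,r').$$
For $t\in\lambda^{-n}\mathbb D(a,r')$ we obtain a holomorphic graph $x=\gamma_t(y)$ through $(t,y_q)$, defined for all $y\in\mathbb D$, with
$$\gamma_t(\mathbb D)\subset\lambda^{-n}\Delta.\tag{6}$$
Along this graph, $G^+$ is a positive constant and $\partial G^+\ne0$.

The open set $E$ fills at least the fraction $(r'/r_0)^2$ of each disc $\mathbb D(0,r_0|\lambda|^{-n})$ with $n\ge n_1$. Upper semicontinuity and the sub-mean value inequality therefore give:

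$(*)$ *If $u$ is subharmonic near $0$, and $u\le c$ on $E$ near $0$, then $u(0)\le c$.*

**Step 2: the foliation extends to $p$.** Apply an automorphism of $\mathbb D$ to the coordinate $y$, so that now $q=(0,0)$ and $p=(0,y_p)$.

Near $q$, the graphs $\gamma_t$ are leaves of the given foliation, since both are tangent to $\ker\partial G^+$. By (6) and Cauchy's estimate, $\gamma_t'(0)\to0$ as $t\to0$ in $E$. So the foliation is transverse to $\{y=0\}$ at $q$. Its leaves near $q$ are therefore graphs
$$x=\gamma(t,y)=\sum_{j\ge0}c_j(t)y^j,\qquad\gamma(t,0)=t,$$
with $\gamma$ holomorphic near $(0,0)$. For small $t\in E$, this is the Taylor series of $\gamma_t$, so it converges on $\mathbb D$.

By Cauchy's estimates, the subharmonic functions $j^{-1}\log|c_j|$ are uniformly bounded above near $0$. Let $u$ be the upper semicontinuous regularization of their limit superior. It is subharmonic or identically $-\infty$, and $u\le0$ on $E$ near $0$. By $(*)$, $u(0)\le0$.

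Fix $r$ with $|y_p|<r<1$. By Hartogs' lemma, the series defines a holomorphic function $\gamma$ on a neighbourhood of $\{0\}\times\overline{\mathbb D}_r$.

Take $t_n=\lambda^{-n}a$. By (6), $\gamma(t_n,y)/t_n$ lies in the compact set $a^{-1}\Delta$, which omits $0$. Hence $\gamma(0,y)=0$ and $\partial_t\gamma(0,y)\ne0$ for $|y|\le r$. For small $\varepsilon$, the map $(t,y)\mapsto(\gamma(t,y),y)$ is therefore a biholomorphism from $\mathbb D_\varepsilon\times\mathbb D_r$ onto an open set containing $p$ and $q$.

**Step 3: $G^+$ is constant on the extended leaves near $p$.** On $\mathbb D_\varepsilon\times\mathbb D_r$ put
$$v(t,y)=G^+(\gamma(t,y),y),\qquad w(t,y)=v(t,y)-v(t,0).$$
After decreasing $\varepsilon$, we have $w=0$ near $\mathbb D_\varepsilon\times\{0\}$.

Let $P=\{t\in\mathbb D_\varepsilon:v(t,0)>0\}$. This open set contains $E\cap\mathbb D_\varepsilon$. For $t\in P$, the function $v(t,\cdot)$ is continuous, harmonic where positive, and equal to a positive constant near $0$. So it is constant on $\mathbb D_r$. Hence $w=0$ on $\overline P\times\mathbb D_r$, where the closure is taken in $\mathbb D_\varepsilon$. Off this closed set, $w=v$ is psh and nonnegative. Being continuous, $w$ is therefore psh and nonnegative on the whole bidisc.

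Let $\Omega$ be the complement of $\operatorname{supp}dd^cw$ in the bidisc. We use the standard fact that the complement of the support of a positive closed $(1,1)$-current in a pseudoconvex domain is pseudoconvex. Let $\varrho(t)>0$ be the largest radius such that $\{t\}\times\mathbb D_{\varrho(t)}\subset\Omega$. By pseudoconvexity, $-\log\varrho$ is subharmonic on $\mathbb D_\varepsilon$. We have $\varrho=r$ on $P$, so $(*)$ gives $\varrho(0)=r$.

Thus $w$ is pluriharmonic near $(0,y_p)$. It is nonnegative and vanishes at that point, so it vanishes nearby. Hence $p$ is foliated. ∎

**Lemma 9.** *No point of $J^*$ is foliated.*

*Proof.* Suppose that $p\in J^*$ is foliated. Take balls $U\Subset U'$ centred at $p$, and a bounded nonvanishing holomorphic vector field $X$ on $U'$ tangent to the foliation $\mathcal F$. Put
$$X_n(z)=Df^n(z)\,X(z)\in\mathbb C^2\qquad(z\in U',\ n\in\mathbb Z).$$

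Let $z\in J^*\cap U\cap f^{-n}(U)$. On a small ball around $z$, the function $G^+$ is constant along the leaves of both $\mathcal F$ and $(f^n)^*\mathcal F$. Since $z\in\partial K^+$, this ball contains a nonempty open set on which $G^+>0$ and $\partial G^+\neq0$. There both foliations are tangent to $\ker\partial G^+$, so they agree on the ball. Thus
$$X_n\text{ is proportional to }X\circ f^n\text{ near }z.\tag{7}$$

The chain rule and the bound $\log^+|f^n|=O(d^{|n|})$ give $\log^+\|Df^n\|=O(d^{|n|})$ on $U'$. Since $f$ has constant Jacobian, the same bound holds for $(Df^n)^{-1}$. Hence
$$\big|\log|X_n|\big|=O(d^{|n|})\quad\text{uniformly on }U'.$$

For a uniformly random unit linear form $\ell$ on $\mathbb C^2$ and $n\ne0$, the probability that $|\ell(X_n(p))|<|X_n(p)|/|n|$ is $n^{-2}$. By the Borel–Cantelli lemma, we can choose $\ell$ so that this inequality holds for only finitely many $n$, and so that $\ell(X_n(p))\ne0$ for all $n$. Choose a linear form $\ell'$ independent of $\ell$, and set
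$$h_n=\frac{\ell'(X_n)}{\ell(X_n)}\quad\text{on }U.$$
By (7) and the chain rule, $h$ is compatible.

The psh functions $d^{-|n|}\log|\ell(X_n)|$ are uniformly bounded above on $U'$ and uniformly bounded below at $p$. So they are bounded in $L^1_{\rm loc}(U')$, and their Laplacians have bounded mass on $U$. The first bound controls $\int_U\log^+|h_n|\,\beta^k$. By the Poincaré–Lelong formula, the second controls the polar divisor of $h_n$. Thus $M(h_n)=O(d^{|n|})$.

By Theorem D, $h_0$ is rational and $h_1=h_0\circ f$. In other words, the rational line field $\ker(\ell'-h_0\ell)$ on $\mathbb C^2$ is $f$-invariant. This contradicts (iii). ∎

*Proof of Theorem A.* Suppose that $J^+$ is subordinate to a holomorphic foliation in some open set. By Lemma 7, the open set of foliated points meets $J^+$. Pass to an iterate of $f$ with a saddle fixed point $p$. Since $W^s(p)$ is dense in $J^+$, it contains a foliated point. By Lemma 8, the point $p\in J^*$ is foliated. This contradicts Lemma 9. ∎

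## References

[BF] G. Buzzard, J. E. Fornæss, *Compositional roots of Hénon maps*, arXiv preprint, 1995.

[BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$. IV*, Invent. Math. 112 (1993), 77–125.

[BPV] S. Bera, R. Pal, K. Verma, *A rigidity theorem for Hénon maps*, Eur. J. Math. 6 (2020), 508–532.

[Br] M. Brunella, *Minimal models of foliated algebraic surfaces*, Bull. Soc. Math. France 127 (1999), 289–305.

[BS1] E. Bedford, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$: currents, equilibrium measure and hyperbolicity*, Invent. Math. 103 (1991), 69–99.

[BS2] E. Bedford, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$. II*, J. Amer. Math. Soc. 4 (1991), 657–679.

[BT] E. Bedford, B. A. Taylor, *The Dirichlet problem for a complex Monge–Ampère equation*, Invent. Math. 37 (1976), 1–44.

[BV] S. Bera, K. Verma, *Rigidity of the escaping set of polynomial automorphisms of $\mathbb C^2$*, arXiv:2601.07681.

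[CD1] S. Cantat, R. Dujardin, *Holomorphically conjugate polynomial automorphisms of $\mathbb C^2$ are polynomially conjugate*, arXiv:2403.19621.

[CD2] S. Cantat, R. Dujardin, *Some rigidity results for polynomial automorphisms of $\mathbb C^2$*, arXiv:2411.10339.

[D] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.

[DF] R. Dujardin, C. Favre, *The dynamical Manin–Mumford problem for plane polynomial automorphisms*, J. Eur. Math. Soc. 19 (2017), 3421–3465.

[DS] T.-C. Dinh, N. Sibony, *Rigidity of Julia sets for Hénon type maps*, arXiv:1301.3917.

[FM] S. Friedland, J. Milnor, *Dynamical properties of plane polynomial automorphisms*, Ergodic Theory Dynam. Systems 9 (1989), 67–99.

[I] H. Inou, *Extending local analytic conjugacies*, Trans. Amer. Math. Soc. 363 (2011), 331–343.

[P] C. Favre, T. Firsova, L. Palmisano, J. Raissy, G. Vigny (eds.), *Hénon maps: a list of open problems*, Arnold Math. J. (2024).

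[Sg] C. L. Siegel, *Meromorphe Funktionen auf kompakten analytischen Mannigfaltigkeiten*, Nachr. Akad. Wiss. Göttingen (1955), 71–77.

[Si] N. Sibony, *Dynamique des applications rationnelles de $\mathbb P^k$*, Panor. Synthèses 8 (1999), 97–185.

[V] G. Vigny, *Rigidity of the Julia set for Hénon–Sibony maps*, arXiv:2605.20935.
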